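\documentclass[a4paper,11pt,reqno]{article}
\usepackage[plain]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sect}[thm]{}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bf}}
\makeatother
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{{\rm H}}
\newcommand{\spe}{{\rm sp}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}

\title{Sections, Hasse--Witt Divisors and Curves\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
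\maketitle

\begin{quotation}
\noindent\small{\bf Abstract.}
We prove the section conjecture for all hyperbolic curves over finitely generated fields of characteristic $p$ whose moduli have transcendence degree at least three: every section of the tame fundamental group sequence comes from a purely inseparable point or from a cusp. For projective curves this is a statement about the usual \'etale fundamental group. We specialize a section to the divisors of the base along which the $p$-rank of an \'etale cover drops, show that its Kummer class is algebraic there, and return to the generic point by a Lefschetz theorem.
\end{quotation}

\section*{Introduction}

\subsection*{Sections in characteristic $p$.}
Let $K$ be a finitely generated field of characteristic $p>0$ and $X/K$ a hyperbolic curve. Its tame fundamental group sits in an exact sequence
\begin{equation*}\tag*{$\pi_1^{\rm t}(X/K)$}
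1\longrightarrow\pi_1^{\rm t}(X\otimes_K\bar K)\longrightarrow\pi_1^{\rm t}(X)\longrightarrow G_K\longrightarrow1,
\end{equation*}
which is the \'etale fundamental group sequence if $X$ is projective. Each point of $X$ over the perfect closure $K^{\rm perf}$ defines a conjugacy class of \textbf{sections}. A section is \textbf{cuspidal} if it factors through the decomposition group of a cusp. Grothendieck's section conjecture, transposed to characteristic $p$, predicts that there are no other sections.

Some hypothesis is needed, since a projective curve over $\F_q$ without rational points has sections but no purely inseparable points over $\F_q(t)$. Let $m(X)$ be the \textbf{number of moduli} of $X$, i.e., the least transcendence degree over $\F_p$ of an algebraically closed field of definition of $X\otimes_K\bar K$. The problem is then:
\begin{center}
(\dag)~\parbox[t]{13.5cm}{\textit{If $m(X)>0$, is every non-cuspidal section of $\pi_1^{\rm t}(X/K)$ induced by a point of $X(K^{\rm perf})$?}}
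\end{center}
The closest earlier result is due to Watanabe \cite{Wat}. Extending work of Hain \cite{Hain} in characteristic $0$, he showed that the generic curve of genus $g\geq4$ with an abelian level structure of level $\ell^n$ has no section. In characteristic $0$, generic pointed curves were treated by Luo and Watanabe \cite{LW}, and a proof of the $p$-adic section conjecture has been announced in \cite{OAI}. We do not use these results. We answer (\dag) for all curves with at least three moduli (see Thm.~\ref{thm:main} and Cor.~\ref{cor:affine}, below):

\bigskip\noindent{\bf Theorem A.} {\it
Let $X$ be a hyperbolic curve over a finitely generated field $K$ of characteristic $p>0$ with $m(X)\geq3$. Then every section of $\pi_1^{\rm t}(X/K)$ is cuspidal or induced by a point of $X(K^{\rm perf})$. If $X$ is projective, then $X(K^{\rm perf})$ is in bijection with the set of conjugacy classes of sections of $\pi_1(X)\to G_K$.}

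\bigskip
There is no restriction on $p$ or on the genus, and $X$ may have rational points. For example, the theorem applies to the generic point of every subvariety of dimension $\geq3$ of the moduli space $M_g$, over any finitely generated field of definition. We do not settle the cases $m(X)=1,2$.

\subsection*{Specialized sections.}
Spread a projective $X$ out over a variety $B$. Call a prime divisor $D\subset B$ a \textbf{Hasse--Witt divisor} if the $p$-rank of some \'etale cover of $X$ drops along $D$. There are many of these, by a theorem of Tamagawa. Along $D$ some Artin--Schreier covers acquire bad reduction, and a specialized section that does not come from a point must lift to the complement of the resulting nodes. Where two such degenerations meet, the sum of two Artin--Schreier classes produces a node that moves with a free parameter. As in Bresciani's work on the $t$-birational section conjecture \cite{Bre}, a section that lifts to the complement of a moving point comes from a point. This leads to (see Thm.~\ref{thm:special} and Prop.~\ref{prop:divisor}, below):

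\bigskip\noindent{\bf Proposition B.} {\it
Let $X$ be projective with $m(X)\geq3$ and let $B$ be sufficiently small. Then every section $s$ specializes at every point of $B$, and at closed points the specialized section comes from a rational point. Given a base point $x_0\in X(B)$, the prime-to-$p$ Kummer class of $s$ becomes the class of a point of $X$ over a finite extension of the function field of each Hasse--Witt divisor.}

\subsection*{Back to the generic point.}
The second ingredient is a Lefschetz theorem. It rests on the semistable form, due to Lazda and P\'al \cite{LP}, of Morrow's crystalline Lefschetz $(1,1)$ theorem \cite{Mor}. We prove it in Sect.~\ref{sec:lef}.

\bigskip\noindent{\bf Proposition C.} {\it
Let $B$ be a smooth connected $\F_p$-variety with function field $K$, let $A/B$ be an abelian scheme and $c\in\HH^1(B,V_\ell A)$, $\ell\neq p$. Let $\mathcal D$ be a set of prime divisors of $B$ such that
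\begin{enumerate}
\item[\rm(i)] for each $D\in\mathcal D$, the restriction of $c$ to some finite extension $L$ of $\kappa(D)$ lies in $A(L)\otimes\Q_\ell$;
\item[\rm(ii)] for all $f_1,f_2\in K$, the valuations of infinitely many $D\in\mathcal D$ are trivial on $\F_p(f_1,f_2)$.
\end{enumerate}
Then $c$ lies in $A(K)\otimes\Q_\ell$.}

\subsection*{Notation.}
The fields $K$, $L$, $\kappa$ are finitely generated over $\F_p$, and $\ell$ is a prime $\neq p$. We put $G_K={\rm Aut}(\bar K/K)$ and tacitly extend valuations to $\bar K$. Write $\Z'=\prod_{\ell\neq p}\Z_\ell$ and $T'A=\prod_{\ell\neq p}T_\ell A$.

From now on, a \emph{curve} $X$ is smooth, projective and geometrically connected of genus $\geq2$, with Jacobian $J$. For a hyperbolic curve $U$, possibly affine, $\bar\pi(U)$ is the geometric tame fundamental group. We write $\tilde U$ for the inverse limit of the smooth compactifications of the finite levels of the universal tame cover of $U\otimes\bar K$. The group $\pi_1^{\rm t}(U)$ acts on $\tilde U$. A \emph{point} of $\tilde U$ is a closed point.

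A \emph{model} for $X/K$ is a smooth connected $\F_p$-variety $B$ with function field $K$, over which $X$ is spread out to a smooth projective family. We write $X_b$ for the fibre over $b\in B$, and $X_D$ for the fibre over the generic point of a subvariety $D$. The model is \emph{good} if $J$ has constant $p$-rank and the non-empty fibres of $B\to M_g$ have dimension $\dim B-m(X)$. Every sufficiently small model is good. On a good model, $m(X_D)\geq m(X)-{\rm codim}\,D$.

\section{Preliminaries: Sections and weights}

\subsection*{$p$-sections.}
Wild inertia need not die when a section is specialized, so we work with a slightly larger class of subgroups.

\begin{sect}
We use the following standard facts. The group $\bar\pi(X)$ is finitely generated and torsion free, with ${\rm cd}_p\leq1$. The inertia groups of distinct cusps meet trivially, both in $\bar\pi(U)$ and in its maximal pro-$\ell$ quotient. For an abelian variety $A/K$, the group $A(K)$ is finitely generated. No open subgroup of $G_K$ acts on a non-zero subquotient of $V_\ell A$ trivially or by the cyclotomic character, and that character has infinite image. We refer to these last facts as \emph{weights}.
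\end{sect}

\begin{defn}
A \textbf{$p$-section} of $U/K$ is a closed subgroup $N\subset\pi_1^{\rm t}(U)$ with open image in $G_K$ such that $N\cap\bar\pi(U)$ is pro-$p$. It is \textbf{geometric} if it fixes a point of $\tilde U$.
\end{defn}

We identify a section with its image. It is geometric if and only if it is cuspidal or induced by a point over $K^{\rm perf}$.

\begin{lem}\label{lem:unique}
A $p$-section $N$ of a curve $X$ fixes at most one point of $\tilde X$. If an open subgroup of $N$ is geometric, then so is $N$, and $N\cap\bar\pi(X)=1$.
\end{lem}

\begin{proof}
After a finite extension of $K$, two fixed points would have distinct rational images $y,y'$ on some \'etale cover $Y$, and these would define the same section. By Kummer theory, $y-y'$ is divisible by all integers in $J_Y(K^{\rm perf})$. So it vanishes at all closed points of a model, which is absurd.

If an open subgroup of $N$ is geometric, then so is an open normal subgroup, and its unique fixed point is fixed by $N$. Finally, $\bar\pi(X)$ acts freely on points.
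\end{proof}

The next lemma is Nakamura's weight argument \cite{Nak}.

\begin{lem}\label{lem:cusp}
Let $U/\kappa$ be open in a curve and $M\subset\pi_1^{\rm t}(U)$ a closed subgroup with open image in $G_\kappa$. Let $\Theta\subset M\cap\bar\pi(U)$ be a closed normal subgroup of $M$ that is a quotient of $\Z'(1)$ as an $M$-module. If $\Theta\neq1$, then $M$ fixes a cusp of $\tilde U$. In particular, $\Theta=1$ if $U$ is projective.
\end{lem}

\begin{proof}
We may assume that $\Theta$ is pro-$\ell$. Let $Y$ be a compactified Galois level of $\tilde U$. By weights, $\Theta$ dies in the $\ell$-adic Tate module of $Y/\Theta$. So the cyclic $\ell$-cover $Y\to Y/\Theta$ has no non-trivial unramified subcover, and it is totally ramified at some cusp. By compactness $\Theta$ fixes a cusp of $\tilde U$. This cusp is unique, hence fixed by $M$.
\end{proof}

\begin{sect}\label{para:spec}
Let $N$ be a $p$-section of $U/K$ and $w$ a discrete valuation of $K$ with finitely generated residue field $\kappa$. Let $N_w\supset I\supset W$ be the preimages in $N$ of the decomposition, inertia and wild inertia groups. Then $W$ is pro-$p$ and $I/W\cong\Z'(1)$. Choose a complement $\Theta_w$ of $W$ in $I$, and let $M_w$ be its normalizer in $N_w$. The Frattini argument and coprime action give
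\[
N_w=M_w\cdot[W,\Theta_w],\qquad M_w\cap I=\Theta_w\times C_W(\Theta_w).
\]
Suppose $U$ is open in a curve and has good reduction $U_\kappa$, so that we have $\spe\colon N_w\to\pi_1^{\rm t}(U_\kappa)$. If $\spe(\Theta_w)\neq1$, then $\spe(M_w)$ fixes a cusp by Lem.~\ref{lem:cusp}. Otherwise, and in particular for projective $U$, the group $\spe(N_w)=\spe(M_w)$ is a $p$-section of $U_\kappa$ (cf.\ \cite{Stix} Prop.~91).
\end{sect}

\subsection*{Kummer classes.}
We write $\delta$ for the Kummer map of an abelian scheme $A$, with values in $\HH^1(-,T'A)$.

\begin{sect}\label{para:kummer}
Let $B$ be a model for $X$, $x_0\in X(B)$, and $N$ a $p$-section with image $G_K$. Comparing $N$ with the section of $x_0$ gives a class $c(N)\in\HH^1(K,T'J)$, which is $\delta(x-x_0)$ for the section of a point $x$. By \ref{para:spec} and purity of the branch locus, $c(N)$ lies in $\HH^1(B,T'J)$.

At a closed point $b$, a class $a\in\HH^1(B,T'A)$ has a value $a(b)$ in $\HH^1(\kappa(b),T'A)$, which is the prime-to-$p$ part of $A(\kappa(b))$. Its vanishing is insensitive to extensions of $\kappa(b)$. By Chebotarev's theorem, every non-empty open subset of $\pi_1(B)$ contains Frobenius elements of a Zariski dense set of closed points.
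\end{sect}

The following argument goes back to Serre \cite{Ser} and Stoll \cite{Sto}.

\begin{lem}\label{lem:cheb}
Let $a_1,\dots,a_r\in\HH^1(B,T'A)$ be non-zero. There is a non-empty open $\Omega\subset\pi_1(B)$ such that all $a_i(b)$ are non-zero whenever a Frobenius element at $b$ lies in $\Omega$.
\end{lem}

\begin{proof}
Replace $a_i$ by a non-zero $\ell_i$-adic component. A torsion class is the class of an $\ell_i$-power torsion section and vanishes nowhere, so we discard these.

Let $\Pi$ be the kernel of the action of $\pi_1(B)$ on $\bigoplus_iT_{\ell_i}A$. For $V=V_{\ell_i}A$, the group $\HH^1(\pi_1(B)/\Pi,V)$ embeds in the invariants of $\HH^1(\mathfrak g,V)$, where $\mathfrak g\subset{\rm End}(V)$ is the monodromy Lie algebra. These invariants vanish, as a Frobenius element acts on ${\rm Hom}(\mathfrak g,V)$ with weight $-1$. So $a_i$ restricts to a homomorphism $\Pi\to T_{\ell_i}A$ whose kernel has infinite index. Choose $\gamma\in\Pi$ outside all these kernels. If $g$ is close to $\gamma$, then $a_i(g)\notin(g-1)T_{\ell_i}A$ for all $i$.
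\end{proof}

\begin{cor}\label{cor:interpol}
Let $c\in\HH^1(B,T'J)$ and let $Z$ be a closed subset of the family $X$, not equal to $X$. Suppose that for all closed $b$ in a dense open subset of $B$ there is a geometric point $z(b)$ of $Z_b$ with $c(b)=\delta(z(b)-x_0)$. Then $c=\delta(z-x_0)$ over a finite extension of $K$, for some point $z$ of $X$.
\end{cor}

\begin{proof}
After a finite extension and shrinking, $Z$ is a union of sections $z_i$. Apply Lem.~\ref{lem:cheb} to the classes $c-\delta(z_i-x_0)$.
\end{proof}

\section{Reductions of \'etale covers}

\subsection*{Resolved points.}
Fix $w$ and $\kappa$ as in \ref{para:spec}, and a curve $X$ with good reduction at $w$.

\begin{sect}\label{para:resolved}
Finite \'etale maps of curves over $\bar K$ extend to their stable models (\cite{LL} Prop.~4.4). A Galois \'etale cover $Y$ of $X\otimes\bar K$ \textbf{resolves} $x\in X_\kappa(\bar\kappa)$ if its stable reduction has a node above $x$ on a component that dominates $X_\kappa$. By the Galois action, all points above $x$ on dominating components are then nodes.

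A smooth point on a non-contracted component cannot map to a node, since the two coordinates at the node would pull back to divisors of a constant. So every larger Galois cover resolves $x$, too. In particular, finitely many resolved points are resolved by a single cover.
\end{sect}

The fixed point argument in the next proof is a form of those of Pop--Stix \cite{PS} and Hoshi--Mochizuki \cite{HM}.

\begin{prop}\label{prop:lift}
Let $N$ be a $p$-section of $X$ and $\Sigma$ a finite set of resolved points. Then either $\spe(N_w)$ is geometric, or, after a finite extension of $\kappa$, an open subgroup of $\spe(N_w)$ is the image of a $p$-section of $X_\kappa\setminus\Sigma$.
\end{prop}

\begin{proof}
Let $Y$ resolve $\Sigma$. By Lem.~\ref{lem:unique} we may shrink $N$ and enlarge $K$. So assume that $Y$ is defined over $K$, has split stable reduction, and $N\subset\pi_1(Y)$. The group $M=M_w$ acts on the tower of admissible covers of the geometric special fibre of $Y$. We claim that $M$ fixes a vertex or an edge of the dual graph of each characteristic finite level $Y'$.

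The dual graph $\cT$ of the maximal pro-$\ell$ admissible cover of $Y'$ is a pro-$\ell$ tree. Let $\theta\cong\Z_\ell(1)$ be a small open subgroup of the $\ell$-part of $\Theta_w$. It is normal in $M$ and acts trivially on $Y'$.

First, $\theta$ fixes a vertex of $\cT$. Otherwise it has no fixed vertex in the dual graph $\Gamma$ of some characteristic finite level. All vertex stabilizers then lie in $\ell\theta$, so $\theta\to\theta/\ell\theta$ factors through the free pro-$\ell$ fundamental group of the graph $\Gamma/\theta$. Hence an open subgroup of $\theta$ has non-zero image in $\HH_1(\Gamma,\Z_\ell)$. This contradicts weights, because $M$ acts on $\HH_1(\Gamma,\Z_\ell)$ through a finite group. So the fixed graph $\cT^\theta$ is non-empty, and it is connected by \cite{RZ} Thm.~3.7.

Next we determine its shape. At a fixed node $e$, a generator of $\theta$ acts on the two branches by elements $\chi_1(e),\chi_2(e)\in\Z_\ell(1)$, which depend continuously on $e$. The local equation $xy=t^n$ shows that $\chi_1(e)+\chi_2(e)\neq0$. Moreover, $\chi_i(e)=0$ if and only if $\theta$ acts trivially on the corresponding component. This is the case whenever $\theta$ fixes two nodes on that component.

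If $\cT^\theta$ has no edge, it is one vertex. Otherwise, by connectedness, any continuous map from its compact set of edges to a profinite set is constant as soon as it agrees on adjacent edges. This applies to $\chi_1\otimes\chi_2$. If the constant is non-zero, no two edges are adjacent, and there is just one edge. If it is zero, apply the same remark to the map sending an edge to its unique end on which $\theta$ acts trivially. We find that $\cT^\theta$ is a star. In all cases $M$ fixes the centre of $\cT^\theta$, which proves the claim.

By compactness, a subgroup $M'\subset M$ of index $\leq2$ stabilizes a component $\tilde Z$ of the universal admissible cover, lying over a component $Z$ of the special fibre of $Y$. If $Z$ is contracted in $X_\kappa$, then $\spe(M')$ fixes a point of $\tilde X_\kappa$. Otherwise, the complement $Z^\circ$ of the nodes maps to $X_\kappa\setminus\Sigma$, and $\tilde Z$ is its compactified universal tame cover. So $\spe|_{M'}$ lifts to
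\[
M'\longrightarrow\pi_1^{\rm t}(Z^\circ)\longrightarrow\pi_1^{\rm t}(X_\kappa\setminus\Sigma).
\]
By Lem.~\ref{lem:cusp}, either the image fixes a cusp, or $\Theta_w\cap M'$ dies and the image is a $p$-section. Since $\spe(M')$ is open in $\spe(N_w)$, we are done by Lem.~\ref{lem:unique}.
\end{proof}

\subsection*{Degenerating Artin--Schreier covers.}
As in Tamagawa's resolution of nonsingularities \cite{Tam2}, resolved points come from drops of the $p$-rank.

\begin{sect}\label{para:AS}
Let $X$ be a smooth projective family of curves over a valuation ring $(R,\mathfrak m)$ of characteristic $p$ with algebraically closed fraction field $F$, and let $X_0$ be its special fibre. Then $\HH^1(X_F,\F_p)$ is the group of Frobenius invariants in $\HH^1(X,\mathcal O)\otimes F$. The classes in $\HH^1(X,\mathcal O)$ are those that come from $X_0$. We call the others \textbf{degenerate}.

A degenerate class has the form $a=\alpha/\lambda$ with $\alpha$ unimodular and $\lambda\in\mathfrak m$. Its \textbf{depth} is the valuation of $\lambda$, and its \textbf{leading line} is spanned by the reduction $\bar\alpha$. The equation ${\rm Frob}(\alpha)=\lambda^{p-1}\alpha$ reads, on \v Cech cocycles,
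\[
\alpha_{ij}^p-\lambda^{p-1}\alpha_{ij}=f_j-f_i .
\]
So $\bar\alpha$ is killed by Frobenius, and the $d\bar f_i$ glue to a regular differential $\omega(\bar\alpha)$ on $X_0$. The map $\omega$ is the usual $p$-linear injection from the kernel of Frobenius to $\HH^0(X_0,\Omega^1)$. In particular, depths and leading lines are preserved by \'etale pullback.

We say that \textbf{the $p$-rank drops} over $R$ if some finite \'etale cover of the $R$-scheme $X$ carries a degenerate class.
\end{sect}

\begin{lem}\label{lem:zeros}
In the setting of \ref{para:resolved}, let $a=\alpha/\lambda$ be a degenerate class on a finite \'etale cover $X'$ of the smooth model of $X$. Then the zeros of $\omega(\bar\alpha)$ map to resolved points.
\end{lem}

\begin{proof}
The equations $z_i^p-\lambda^{p-1}z_i=f_i$ define a model of the cover given by $a$, finite and flat over $X'$. Its special fibre $z_i^p=\bar f_i$ is integral, homeomorphic to $X'_0$, and singular above the zeros of $\omega(\bar\alpha)$. The model is therefore normal, and dominated by the stable model. A stable curve has no unibranch singularity. By Zariski's main theorem, the fibre of the stable model over each singular point is a connected union of components. It meets the dominating component in a node. Now pass to the Galois closure over $X$.
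\end{proof}

\begin{lem}\label{lem:pencil}
If the $p$-rank drops over $R$, then some Galois \'etale cover of $X$ has a degenerate class $a$ and a deck transformation $g$ such that $a$ and $ga$ have different leading lines.
\end{lem}

\begin{proof}
Put $\pi=\pi_1(X_0)$ and $Q=\HH^1(\ker(\pi_1(X_F)\to\pi),\F_p)$. This is the colimit of the groups $\HH^1(X'_F,\F_p)$ over the \'etale covers $X'$ of $X$, and exactly the degenerate classes survive in it. So $Q\neq0$.

Suppose that $\pi$ stabilizes every leading line. For $\gamma$ in the closed commutator subgroup $\pi'$ and $0\neq a\in Q$, the class $\gamma a-a$ is zero or has smaller depth than $a$. The orbit of $a$ spans a finite group, so $\gamma$ acts unipotently on it. Hence the pro-$\ell$ elements of $\pi'$ act trivially on $Q$.

Let $X_1\to X_0$ be a connected \'etale cover, with genera $g_1>g_0$. At most $\ell^{2g_0}$ characters of order $\ell$ of $\pi_1(X_1)$ vanish on $\pi'\cap\pi_1(X_1)$. The Prym variety of a character of order $\ell$ is ordinary unless a non-zero multiple of the character lies on Raynaud's theta divisor (\cite{Ray}; \cite{ST} Thm.~1.1, Prop.~1.3). This excludes $O(\ell^{2g_1-1})$ of the $\ell^{2g_1}$ characters. So for large $\ell$ there is a cyclic cover $X_2\to X_1$ of degree $\ell$, with ordinary Prym variety, whose group is generated by a pro-$\ell$ element $\gamma\in\pi'\cap\pi_1(X_1)$.

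This $\gamma$ acts non-trivially on $\HH_1(X_2,\F_p)$. So for some $\gamma'\in\pi_1(X_2)$, the commutator $[\gamma,\gamma']$ has non-trivial $p$-part. We obtain a subgroup $Z\cong\Z_p$ of $\pi$ acting trivially on $Q$. Let $\tilde Z$ be its preimage in $\pi_1(X_F)$. By Hochschild--Serre, $Q\cong\HH^1(Z,Q)$ embeds in $\HH^2(\tilde Z,\F_p)=0$, a contradiction.
\end{proof}

\subsection*{Hasse--Witt divisors.}
A prime divisor of a model is a \textbf{Hasse--Witt divisor} if the $p$-rank drops over its valuation ring in $\bar K$. Such divisors are supplied by the following result of Tamagawa \cite{Tam1}, which we quote from \cite{ST} Prop.~2.4 and Prop.~1.3.

\begin{thm}[Tamagawa]\label{thm:tam}
Let $X$ be a smooth projective family of curves of genus $\geq2$ over $\bar\F_p[[t]]$ whose geometric generic fibre is not defined over $\bar\F_p$. Then there are finite \'etale covers $X''\to X'\to X$, the first one cyclic of degree prime to $p$, such that the new part of the Jacobian of $X''/X'$ has ordinary generic fibre and non-ordinary special fibre.
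\end{thm}

\begin{cor}\label{cor:many}
Let $B$ be a good model for $X$.
\begin{enumerate}
\item[\rm(i)] If $m(X)\geq2$ and $A/B$ is an abelian scheme of constant $p$-rank, then there are Hasse--Witt divisors $D_1,\dots,D_r$ such that $A(K)\to\bigoplus_iA(\kappa(D_i))$ is injective.
\item[\rm(ii)] If $m(X)\geq3$, then the Hasse--Witt divisors satisfy condition {\rm(ii)} of Prop.~C.
\end{enumerate}
\end{cor}

\begin{proof}
Let $Z\subset B$ be a subvariety with $m(X_Z)>0$ and $b$ a regular closed point of $Z$. Apply Thm.~\ref{thm:tam} to a branch at $b$ of a curve in $Z$ along which the moduli vary. The covers extend to an \'etale neighbourhood of $b$, where the Hasse invariant of the new part vanishes at $b$ but not on $Z$. Thus:
\begin{center}
$(*)$\quad some Hasse--Witt divisor has a branch at $b$ that does not contain $Z$.
\end{center}

(i) As the $p$-rank is constant, torsion points specialize injectively. By finite generation it suffices to show that a section $P$ that is torsion on every Hasse--Witt divisor is torsion. Fix such a divisor $D_0$ and replace $P$ by a multiple vanishing on $D_0$. By $(*)$ for $Z=D_0$, infinitely many other Hasse--Witt divisors meet $D_0$. Then $P$ vanishes on all of them, so $P=0$.

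(ii) After shrinking $B$, a transcendence basis of $\F_p(f_1,f_2)$ defines a flat map $B\to\mathbb A^r$ with $r\leq2$. Let $b$ be a regular closed point of a reduced fibre and $Z$ the component through $b$. Then $m(X_Z)>0$. For dimension reasons, every branch at $b$ of a divisor that does not dominate $\mathbb A^r$ contains $Z$. So $(*)$ gives a dominating Hasse--Witt divisor. Remove it from $B$ and repeat.
\end{proof}

\begin{sect}\label{para:crossing}
Let $b$ be a point of a model $B$, with strict henselization $O$. \'Etale covers of $X_{\bar b}$ lift uniquely to $O$. We call $b$ a \textbf{crossing point} if there is such a cover $X'$ with the following two properties. First, its $p$-rank at $b$ is smaller than its generic $p$-rank. Second, for each height one prime $d$ of $O$ at which the $p$-rank of $X'$ is smaller than the generic one, some \'etale cover of $X_{\bar b}$ has larger $p$-rank at $d$ than at $b$. We need two examples.

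(a) If $B$ is good and $m(X)\geq2$, then every closed point is a crossing point. Indeed, the moduli vary along every $d$, so Thm.~\ref{thm:tam} and semicontinuity give both properties.

(b) Every Hasse--Witt divisor $D$ has a smooth dense open subset $D^\circ$ such that the generic point of each Hasse--Witt divisor of $D^\circ$ is a crossing point of $B$. Indeed, spread out a cover $X'$ whose $p$-rank drops at $D$ over an \'etale neighbourhood of the generic point of $D$. Then shrink this neighbourhood until the $p$-rank drops only along a smooth divisor above $D$.
\end{sect}

\begin{lem}\label{lem:moving}
Let $b$ be a crossing point. Then there are a divisorial valuation $w$ of $K$ centred at $b$ and a resolved point $\xi\in X_b(\overline{\kappa(w)})$ that is not algebraic over $\kappa(b)$.
\end{lem}

\begin{proof}
Let $(\bar O,\mathfrak m)$ be the normalization of $O$ in $\bar K$. For an \'etale cover $X''$ of $X_O$ and a non-zero $a\in\HH^1(X''_{\bar K},\F_p)$, consider the fractional $\bar O$-ideal generated by the coordinates of $a$ in a basis of $\HH^1(X'',\mathcal O)$. We claim that one of these ideals is not principal.

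Suppose that all are principal. Then each $a$ is of the form $\alpha/\lambda$ with $\alpha$ unimodular, and ${\rm Frob}(\alpha)=\lambda^{p-1}\alpha$ shows that the denominator $\lambda$ lies in $\bar O$. Let $\alpha/\lambda$ and $\alpha'/\lambda'$ be classes with $\lambda,\lambda'\in\mathfrak m$, pulled back to a common cover. If $\alpha,\alpha'$ are independent modulo $\mathfrak m$, then the ideal of their sum is $(1/\lambda,1/\lambda')$. So $\lambda$ and $\lambda'$ are \emph{comparable}, i.e., one divides the other.

Call $\lambda\in\mathfrak m$ \emph{rich} if it is the denominator of two classes whose numerators are independent modulo $\mathfrak m$. A rich $\lambda$ is comparable with every denominator. In particular it is comparable with its finitely many conjugates over $O$, so the ideal $(\lambda)$ is Galois invariant.

Let $d_1,\dots,d_r$ be the primes occurring in \ref{para:crossing}, and let $\mathfrak p_i\subset\bar O$ lie above $d_i$. Apply Lem.~\ref{lem:pencil} to a valuation ring of ${\rm Frac}(\bar O/\mathfrak p_i)$ dominating $\bar O/\mathfrak p_i$. Lift the resulting classes $a$ and $ga$ to the strictly henselian ring $\bar O_{\mathfrak p_i}$. Their common denominator $\lambda_i$ is rich and does not lie in $\mathfrak p_i$. Hence it lies in no prime above $d_i$.

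Now let $\lambda'\in\mathfrak m$ be the denominator of a class on $X'$ that does not come from $X'_{\bar b}$. Every height one prime containing $\lambda'$ lies above some $d_i$; in particular $r\geq1$. One of the $\lambda_i$, say $\lambda$, divides all the others, so it lies in none of these primes. But $\lambda$ and $\lambda'$ are comparable non-units and thus lie in a common height one prime. This contradiction proves the claim.

Let $a$ have a non-principal ideal. It is defined over a normal variety $B'$, quasi-finite over $B$. The rational map $[a]$ from $B'$ to the bundle of lines in $\HH^1(X'',\mathcal O)$ is undefined at a point $b'$ above $b$. By Zariski's main theorem, the closure of its graph has a point above $b'$ that is transcendental over $\kappa(b)$. Let $w$ be a divisorial valuation centred there.

The reduction of the line $[a]$ at $w$ is not defined over $\overline{\kappa(b)}$. So $a$ does not come from the special fibre, i.e., it is degenerate, and the line spanned by $\omega(\bar\alpha)$ is not defined over $\overline{\kappa(b)}$ either. This line is determined by the divisor of $\omega(\bar\alpha)$. Hence some zero is not algebraic over $\kappa(b)$, and we conclude by Lem.~\ref{lem:zeros}.
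\end{proof}

\section{Specialized sections}

\subsection*{Specialization to crossing points.}
We now use the moving point $\xi$, adapting the idea of \cite{Bre}.

\begin{prop}\label{prop:point}
Let $B$ be a model for $X$ with $x_0\in X(B)$, let $N$ be a $p$-section with image $G_K$, and let $b$ be a crossing point. Then there is a valuation $u$ of $K$, centred at $b$ and with finitely generated residue field, such that $\spe(N_u)$ fixes a point lying over some $x\in X_b(\overline{\kappa(b)})$.
\end{prop}

\begin{proof}
For any such $u$, the Kummer class of $\spe(N_u)$ is pulled back from $\kappa(b)$, by \ref{para:kummer}. Suppose $\spe(N_u)$ fixes a point over $x$. Then $x-x_0$ is infinitely $\ell$-divisible over a finitely generated extension of $\overline{\kappa(b)}$, so $x$ is algebraic over $\kappa(b)$. It is therefore enough to make $\spe(N_u)$ geometric.

Take $w$ and $\xi$ from Lem.~\ref{lem:moving}. If $\spe(N_w)$ is geometric, put $u=w$. Otherwise Prop.~\ref{prop:lift} gives a finite extension $\kappa$ of $\kappa(w)$ and a $p$-section $N'$ of $X_\kappa\setminus\{\xi\}$, with image $G_\kappa$, that lifts an open subgroup of $\spe(N_w)$.

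Choose $\kappa(b)\subset\kappa_0\subset\kappa$ such that $\kappa/\kappa_0$ has transcendence degree one and $\xi$ is not algebraic over $\kappa_0$. Let $E$ be the smooth projective model of $\kappa\bar\kappa_0$ over $\bar\kappa_0$. Then $\xi$ is a map $E\to X_{\bar\kappa_0}$ of some degree $d>0$. The punctured curve $X_\kappa\setminus\{\xi\}$ has good reduction at each closed point $e\in E$. We claim that $\spe(\Theta_e)\neq1$ for some $e$, where $\Theta_e\subset N'$ is as in \ref{para:spec}.

Let $n$ be a power of $\ell$ not dividing $d$, and $X_n\to X_{\bar\kappa_0}$ the pullback of multiplication by $n$ on $J$. Since the Kummer class is pulled back from $\kappa(b)$, the part $N''$ of $N'$ over $\kappa\bar\kappa_0$ lifts to $X_n$. Let $\Gamma\subset X_n\times E$ be the pullback of the graph of $\xi$. In
\[
\Pic(X_n\times E)=\Pic(X_n)\oplus{\rm Hom}(J_{X_n},J_E)\oplus\Pic(E),
\]
the first two components of $\Gamma$ are divisible by $n$, and the third has degree $d$. So there is a function $\varphi$ with
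\[
{\rm div}(\varphi)\equiv\Gamma-\sum_em_e\,(X_n\times e)\pmod n,\qquad\sum_em_e=d .
\]
An $n$-th root of $\varphi$ defines a character $N''\to\mu_n$. It kills the pro-$p$ geometric part of $N''$, so it is the Kummer character of a function $\psi$ on $E$.

Let $t_e$ be a uniformizer at $e$. The $n$-th root of $\varphi t_e^{m_e}$ defines a tame cover with good reduction at $e$. So $\spe(\Theta_e)=1$ implies ${\rm ord}_e\psi\equiv-m_e\pmod n$. If this held for all $e$, then $n$ would divide $d$. This proves the claim.

For such an $e$, the group $\spe(M_e)$ fixes a cusp. By \ref{para:spec} and Lem.~\ref{lem:unique}, the specialization of $\spe(N_w)$ at $e$ is geometric. Let $u$ be the composite of $w$ and $e$.
\end{proof}

\begin{cor}\label{cor:nop}
If $m(X)\geq2$, then every $p$-section $N$ of $X$ satisfies $N\cap\bar\pi(X)=1$.
\end{cor}

\begin{proof}
After a finite extension of $K$, we may assume that $N$ has image $G_K$ and that $X(B)\neq\emptyset$ for a good model $B$. A given finite quotient of $\bar\pi(X)$ factors through the specializations at all points of a dense open subset of $B$. At a closed point of this subset, some specialization kills $N\cap\bar\pi(X)$, by \ref{para:crossing} (a) and Prop.~\ref{prop:point}.
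\end{proof}

\begin{thm}\label{thm:special}
Let $m(X)\geq3$, let $B$ be a good model and $s$ a section. For each $b\in B$, the restriction of $s$ to the decomposition group of $b$ induces a section $s_b$ of $\pi_1(X_b)\to G_{\kappa(b)}$. If $b$ is a crossing point, then $s_b$ is geometric.
\end{thm}

\begin{proof}
For a prime divisor $D$, the specialization of $s$ is a $p$-section of $X_D$, and $m(X_D)\geq2$. By Cor.~\ref{cor:nop}, the inertia group at $D$ dies in $\pi_1(X_D)$. Let $O^h$ be the henselization at $b$. By purity of the branch locus, the map from the Galois group of ${\rm Frac}(O^h)$ to $\pi_1(X_{O^h})=\pi_1(X_b)$ factors through $\pi_1(O^h)=G_{\kappa(b)}$. For the last statement, apply Prop.~\ref{prop:point} on an \'etale neighbourhood of $b$ over which $X$ has a point, and use Lem.~\ref{lem:unique}.
\end{proof}

By construction, the $s_b$ are compatible with further specialization. For closed $b$, we denote by $\sigma(b)\in X_b(\kappa(b))$ the point that induces $s_b$.

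\subsection*{Specialization to Hasse--Witt divisors.}
Along a divisor the resolved points do not move. However, there are enough of them to reach a curve over a finite field.

\begin{prop}\label{prop:divisor}
In the situation of Thm.~\ref{thm:special}, let $x_0\in X(B)$ and let $D$ be a Hasse--Witt divisor. Over a finite extension of $\kappa(D)$ there is a point $x_D$ of $X_D$ with $c(s_D)=\delta(x_D-x_0)$.
\end{prop}

\begin{proof}
We may assume that $s_D$ is not geometric. Take a cover $X'$ with classes $a$ and $ga$ as in Lem.~\ref{lem:pencil}. Their differentials $\omega,\omega'$ are independent, and $a+ga$ is degenerate with differential $\omega+\omega'$. Let $\Sigma$ be the image in $X_D$ of the zeros of these three forms. It consists of resolved points by Lem.~\ref{lem:zeros}. The non-constant function $h=-\omega'/\omega$ takes the values $0,1,\infty$ only above $\Sigma$.

The Fermat curve $C/\F_p$ of degree $p+1$ is a tame cover of $\mathbb P^1$, branched at $0,1,\infty$. Embed it in its Jacobian $A$, which is supersingular. Pulling back along $h$, we find a geometrically Galois tame cover $Z\to X_D$, \'etale outside $\Sigma$, with a non-constant map $\phi\colon Z\to A$. We have $m(Z)\geq m(X_D)\geq2$.

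By Prop.~\ref{prop:lift}, over a finite extension $L$ of $\kappa(D)$ there is a $p$-section $N$ of $Z$ that maps onto $s_D(G_L)$. We may assume that there is a point $z_0\in Z(L)$ above $x_0$. Choose a model $S$ with function field $L$ over which all these data spread out. We take it good for both $Z$ and $X_D$, and quasi-finite over the set $D^\circ$ of \ref{para:crossing} (b). Put
\[
c'=c(N)\in\HH^1(S,T'J_Z),\qquad\gamma=\phi_*c'+\delta(\phi(z_0))\in\HH^1(S,T'A).
\]
For each closed $v\in S$, Prop.~\ref{prop:point} applied to $Z$ gives a geometric point $z(v)$ of $Z_v$ with $c'(v)=\delta(z(v)-z_0)$. It lies above $\sigma(v)$ by Lem.~\ref{lem:unique}, and $\gamma(v)=\delta(\phi(z(v)))$.

Let $T\subset S$ be a Hasse--Witt divisor for $X_D$. Its generic point maps to a crossing point of $B$, where $s$ specializes to a geometric section. So for general closed $v\in T$, the points $\sigma(v)$ lie on a multisection over $T$, and hence so do the $z(v)$. By Cor.~\ref{cor:interpol}, the restriction of $\gamma$ to a finite extension $L_T$ of $\kappa(T)$ is the class of a point $y_T\in A(L_T)$.

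Since $A$ is defined over a finite field, Tate's theorem \cite{Tate} gives $\HH^1(S,T'A)=A(L)\otimes\Z'$. By Cor.~\ref{cor:many} (i), $A(L)$ embeds in a finite sum $\Lambda=\bigoplus_TA(L_T)$. The element $(y_T)\in\Lambda$ is the image of $\gamma$, so it dies in $(\Lambda/A(L))\otimes\Z'$. It follows that $p^k\gamma=\delta(y)$ for some $k\geq0$ and $y\in A(L)$.

The group $A(\bar\F_p)$ has no $p$-torsion, so $p^k\phi(z(v))=y(v)$ for all closed $v\in S$. This equation defines a proper closed subset of the family $Z$. By Cor.~\ref{cor:interpol}, $c'$ is the class of a point of $Z$ over a finite extension of $L$. Let $x_D$ be its image.
\end{proof}

\section{Kummer classes and divisors}\label{sec:lef}

\subsection*{Lifting line bundles.}
We recall the result from $p$-adic cohomology that we need.

\begin{sect}\label{para:LP}
Let $\F$ be a finite field and $\cZ/\F[[t]]$ a projective semistable scheme, with generic fibre $Z$ and special fibre $\cZ_0$. The rigid cohomology $\HH^2(Z/\mathcal E^\dagger)$ is a $(\varphi,\nabla)$-module over the bounded Robba ring. Let $\HH^2(Z/\mathcal R)$ be its base change to the Robba ring. Through log-crystalline cohomology, each $\cL\in\Pic(\cZ_0)$ has a functorial horizontal class $c_1(\cL)\in\HH^2(Z/\mathcal R)$. The main theorem of \cite{LP} states that \emph{$\cL$ lifts to $\Pic(\cZ)\otimes\Q$ if and only if $c_1(\cL)$ lies in $\HH^2(Z/\mathcal E^\dagger)$.}
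\end{sect}

\begin{sect}\label{para:alg}
Call a class in $\HH^2(-,\Q_\ell(1))$ \textbf{algebraic} if it is a $\Q_\ell$-linear combination of Chern classes. On a smooth variety this can be tested on a dense open subset, or on a smooth alteration.

On a projective strict normal crossings variety $\cZ_0$ over $\F$, it can be tested on the components. Indeed, resolve $\mathbb G_m$ by the sheaves $\mathbb G_m$ of the closed strata. Their unit groups and Picard groups are finitely generated. Hence so are $\Pic(\cZ_0)$ and the kernel of the restriction of $\HH^2(\cZ_0,\mathbb G_m)$ to the components. Now use the Kummer sequence
\[
0\to\Pic(\cZ_0)\otimes\Q_\ell\to\HH^2(\cZ_0,\Q_\ell(1))\to V_\ell\HH^2(\cZ_0,\mathbb G_m)\to0 .
\]
\end{sect}

\subsection*{A pencil without monodromy.}
We put divisors from $\mathcal D$ into one fibre of a pencil and deform line bundles away from that fibre. The passage from $\ell$-adic to crystalline monodromy is in the spirit of \cite{Amb}.

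\begin{proof}[Proof of Prop.~C]
Put $V=V_\ell A$. We may shrink $B$ and enlarge its field of constants $\F$. By weights, $\HH^1(B,V)$ is the Frobenius invariant part of $\HH^1(B_{\bar\F},V)$. Let $\cA\to B$ be the dual abelian scheme. The Leray spectral sequence identifies $\HH^1(B,V)$ with the part of $\HH^2(\cA,\Q_\ell(1))$ on which $[-1]$ acts by $-1$. The algebraic classes in this part correspond to $A(K)\otimes\Q_\ell$.

\emph{Step 1: extending $c$.}
Compactify $\cA$ so that $[-1]$ extends. By \cite{dJ} Thm.~7.3 there is a smooth projective alteration $Y$ with an action of a finite group $G$. It is equivariant for a surjection $\epsilon\colon G\to\{\pm1\}$, and $\F(Y)^G$ is purely inseparable over $\F(\cA)^{\pm1}$.

Over $\bar\F$, the pullback of $c$ to the preimage of $\cA$ has lowest weight, so it extends to $Y$. The ambiguity is spanned by divisor classes. These form a semisimple direct summand for Frobenius, as one sees by pairing with curves. So we can choose an extension $c_Y\in\HH^2(Y,\Q_\ell(1))$ with $g^*c_Y=\epsilon(g)c_Y$ for all $g\in G$.

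For $D\in\mathcal D$, let $Y_D$ be the sum of the prime divisors of $Y$ that dominate $\cA\times_BD$. By (i), $c_Y$ is algebraic on a smooth alteration of each component of $Y_D$. Hence it is algebraic on every smooth projective variety that maps to $Y_D$.

\emph{Step 2: the pencil.}
Since $\Pic(Y)$ is finitely generated, every infinite subset of $\mathcal D$ yields a non-zero principal divisor $\sum n_DY_D$. A power of the corresponding function is $G$-invariant and lies in $\F(\cA)$. It has no zero or pole on the generic fibre of $\cA/B$, so it lies in $K$. Using (ii) three times, we find algebraically independent $f_1,f_2,f_3\in K$ whose divisors on $Y$ are supported on the $Y_D$.

Shrink $B$ so that $\psi=(f_1,f_2,f_3)$ maps it to an open $S\subset\mathbb A^3$, with the sheaves $R^i\psi_*V$ lisse and compatible with base change. We use Deligne's weak Lefschetz theorem (\cite{Katz} Cor.~3.4.1): for a lisse sheaf on $S_{\bar\F}$, restriction to a general plane is bijective on $\HH^0$ and $\HH^1$ and injective on $\HH^2$.

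Let $f$ be a general linear combination of the $f_i$, and let $\bar\eta$ be a separable closure of $\F(f)$. The regular scheme $B_{\bar\eta}$ is irreducible by Bertini's theorem. The Leray spectral sequence for $\psi$ gives
\begin{equation}\label{eq:lef}
\HH^1(B_{\bar\F},V)\xrightarrow{\ \sim\ }\HH^1(B_{\bar\eta},V).
\end{equation}
In particular, the geometric monodromy of $f$ on the right hand side is trivial.

\emph{Step 3: line bundles at infinity.}
Apply \cite{dJ} Thm.~8.2 to the closure of the graph of $f$ in $Y\times\mathbb P^1$. We get an alteration $Z$ of its generic fibre, smooth and projective over a finite extension of $\F(f)$. At a place above $\infty$, it has a projective strictly semistable model $\cZ/\F[[t]]$ with a map $q\colon\cZ\to Y$. The special fibre $\cZ_0$ maps to the polar divisor of $f$. By Step 1 and \ref{para:alg}, the class $c_0=q^*c_Y|_{\cZ_0}$ is algebraic.

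We need two further alterations, and we extend the base field as they require. Apply \cite{dJ} Thm.~7.3 to a normal closure of $Z$ over $\cA_{\bar\eta}/\pm1$. This gives a smooth projective alteration $Z_1\to Z$ with a finite group $G_1$, such that $Z_1/G_1$ is generically purely inseparable over $\cA_{\bar\eta}/\pm1$. The map $Z_1\to Y$ is equivariant for a homomorphism $G_1\to G$, so $\epsilon$ is defined on $G_1$.

Next, let $\cZ_2$ be a projective strictly semistable alteration of a model of $Z_1$, chosen so that each composite $Z_1\xrightarrow{g}Z_1\to Z$ induces a morphism $q_g\colon\cZ_2\to\cZ$. Then $q_g^*c_0=\epsilon(g)q_1^*c_0$ for $g\in G_1$. By \ref{para:alg}, these are $\Q$-rational linear conditions on $\Pic(\cZ_0)\otimes\Q_\ell$. So $c_0$ is a $\Q_\ell$-linear combination of classes of line bundles $\cL$ with
\begin{equation}\label{eq:sign}
q_g^*\cL=\epsilon(g)\,q_1^*\cL\quad\text{in }\Pic(\cZ_{2,0})\otimes\Q\qquad(g\in G_1).
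\end{equation}

\emph{Step 4: deformation.}
Spread $Z_1$ out over a smooth open curve over $\F$. Let $\mathcal H_\ell$ resp.\ $\mathcal H_p$ be the $\epsilon$-isotypic part of the second relative $\ell$-adic resp.\ rigid cohomology. Push-forward to $\cA_{\bar\eta}$ maps the stalk of $\mathcal H_\ell(1)$ to $\HH^1(B_{\bar\eta},V)$. A class in the kernel dies on a dense open subset of $Z_1$, so the kernel lies in the span of the divisor classes. By \eqref{eq:lef}, the geometric monodromy of $\mathcal H_\ell$ is virtually unipotent. It is also semisimple \cite{Del}, so it becomes trivial on a finite cover of the base curve.

The $L$-functions of $\mathcal H_\ell$ and $\mathcal H_p$ agree by \cite{KM}. In both theories the poles of weight $4$ count the dimension of $\HH^2_c$, by \cite{Del} and \cite{Ked}. So this dimension equals the rank for $\mathcal H_p$ as well. By duality, $\mathcal H_p$ is constant as an overconvergent isocrystal. In particular, all its horizontal sections over the Robba ring are defined over $\mathcal E^\dagger$.

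Let $\cL$ satisfy \eqref{eq:sign}. Pullback along alterations is injective, so the pullback of $c_1(\cL)$ to $\HH^2(Z_1/\mathcal R)$ is $\epsilon$-isotypic. Hence it is defined over $\mathcal E^\dagger$, and by push-forward so is $c_1(\cL)$. By \ref{para:LP}, $\cL$ lifts to $\Pic(\cZ)\otimes\Q$.

By proper base change, $q^*c_Y$ is therefore algebraic on $\cZ$. N\'eron--Severi groups are invariant under extensions of algebraically closed fields, so $c_Y$ is geometrically algebraic on $Z$, and $c$ is algebraic on $\cA_{\bar\eta}$. Averaging over the Galois group of $\bar\eta/\F(f)$, we find an element of $A(K)\otimes\Q_\ell$ with the same image as $c$ in $\HH^1(B_{\bar\eta},V)$. By \eqref{eq:lef}, it equals $c$.
\end{proof}

\section{The section conjecture}

\subsection*{Projective curves.}
It remains to pass from the Kummer class back to the section.

\begin{thm}\label{thm:main}
Let $X/K$ be a smooth projective curve of genus $\geq2$ with $m(X)\geq3$. Then every section $s$ fixes a unique point of $\tilde X$.
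\end{thm}

\begin{proof}
By Lem.~\ref{lem:unique} only existence is at issue, and we may replace $K$ by finite extensions. Choose a good model $B$ and $x_0\in X(B)$, embed $X$ in $J$ by $x_0$, and put $c=c(s)$.

\emph{Step 1: the class $c$ is rational.}
By Prop.~\ref{prop:divisor}, Cor.~\ref{cor:many} (ii) and Prop.~C, the $\ell$-adic component $c_\ell$ lies in $J(K)\otimes\Q_\ell$ for every $\ell\neq p$. By Cor.~\ref{cor:many} (i), $J(K)$ embeds in $\Lambda=\bigoplus_iJ(L_i)$, where the $L_i$ are fields of definition of finitely many of the points $x_{D_i}$. Each $c_\ell$ maps to the same element $(x_{D_i})\in\Lambda$. So all $c_\ell$ come from one element of $J(K)\otimes\Q$.

The torsion of $\HH^1(B,T_\ell J)$ is $J(K)[\ell^\infty]$. After a finite extension we therefore have $n\geq1$ and $P\in J(K)$ with $nc=n\,\delta(P)$. Thus
\begin{equation}\label{eq:ppower}
n\,(\sigma(b)-P(b))\text{ has $p$-power order for all closed }b\in B.
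\end{equation}

\emph{Step 2: finitely many candidates.}
Let $\Xi$ be the set of $x\in X(\bar K)$ such that $n(x-P)$ has $p$-power order. It is finite, by an argument of Boxall \cite{Box}. Assume that the $n$-torsion points of $J$ are rational. Choose $\gamma\in G_K$ acting on the \'etale Tate module $T_pJ$ as a power of a Frobenius element, with $\gamma\equiv1\bmod p^2$. Then $\gamma$ fixes only finitely many $x\in\Xi$. For any other $x\in\Xi$, say with $\gamma x-x$ of order $p^{j+1}$, the point $\tau=\gamma^{p^j}x-x$ has order exactly $p$. So $x$ lies in one of the finitely many finite sets $X\cap(X-\tau)$. We may now assume $\Xi\subset X(K)$.

\emph{Step 3: covers.}
Let $\Delta\subset\bar\pi(X)$ be open and characteristic, and let $Y$ be the cover with $\pi_1(Y)=\Delta\cdot s(G_K)$. We claim that, over a finite extension, $s$ has the same Kummer class on $Y$ as one of the points $y_1,\dots,y_r$ above $\Xi$.

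For the proof, extend $K$ so that the $y_i$ and a base point $y_0$ are rational, and take $B$ good for $X$ and $Y$. Note that $m(Y)\geq3$. Let $a_i$ be the difference of the Kummer classes of $s$ and $y_i$. Suppose that no $a_i$ is zero, and choose $\Omega$ as in Lem.~\ref{lem:cheb}. Shrink $\Omega$ around a Frobenius element until $\det(1-g\mid T_pJ)$ has constant finite valuation $k$ on it.

If a Frobenius element at $b$ lies in $\Omega$, then the $p$-part of $J(\kappa(b))$ has order $p^k$. By \eqref{eq:ppower}, $\sigma(b)$ lies on $X\cap(P+J[np^k])$. This scheme is finite over $B$, and its geometric generic points lie in $\Xi$. So for general such $b$, the point $\sigma(b)$ is the reduction of a point of $\Xi$. The point of $Y_b$ given by Thm.~\ref{thm:special} lies above $\sigma(b)$, hence equals some $y_i(b)$. Then $a_i(b)=0$, a contradiction.

\emph{Step 4: the limit.}
Put $\Delta^\flat=\ker(\Delta\to T'J_Y)$. Let $\mathcal S_\Delta$ be the set of points of $\tilde X$ above $\Xi$ whose section agrees with $s$ modulo $\Delta^\flat$ on an open subgroup of $G_K$. It is non-empty by Step 3. Let $H_\Delta\subset\bar\pi(X)$ be the group of elements that commute modulo $\Delta^\flat$ with an open subgroup of $s(G_K)$. By weights, $H_\Delta\cap\Delta=\Delta^\flat$, so $H_\Delta$ is closed.

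Above each point of $\Xi$, the set $\mathcal S_\Delta$ is empty or a single $H_\Delta$-orbit. So the $\mathcal S_\Delta$ are compact, and they decrease with $\Delta$. Their intersection $\mathcal S$ is non-empty and consists of finitely many orbits of $H=\bigcap_\Delta H_\Delta$. The group $s(G_K)$ stabilizes $\mathcal S$ and normalizes $H$.

The group $H$ is pro-$p$. Indeed, let $\gamma\in H$ be a non-trivial pro-$\ell$ element, and choose $\Delta$ with $\gamma\notin\Delta$. Then $\gamma$ has non-zero image in the pro-$\ell$ abelianization of $\Delta\langle\gamma\rangle$, which is torsion free. But a power of $\gamma$ lies in $H\cap\Delta\subset\Delta^\flat$ and dies there.

Hence $H\cdot s(G_K)$ is a $p$-section, and $H=1$ by Cor.~\ref{cor:nop}. So $\mathcal S$ is finite, and an open subgroup of $s(G_K)$ fixes a point. We conclude by Lem.~\ref{lem:unique}.
\end{proof}

\subsection*{Affine curves.}
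The remaining case of Thm.~A follows by a limit argument.

\begin{cor}\label{cor:affine}
Let $U/K$ be a hyperbolic curve with $m(U)\geq3$. Then every section $s$ of $\pi_1^{\rm t}(U/K)$ is cuspidal or induced by a point of $U(K^{\rm perf})$.
\end{cor}

\begin{proof}
For sufficiently small characteristic open $\Delta\subset\bar\pi(U)$, the compactified cover $Y_\Delta$ with group $\Delta\cdot s(G_K)$ has genus $\geq2$ and is ramified at all cusps. Geometrically, $U$ is the complement of the branch locus in a quotient of $Y_\Delta$ by a group of automorphisms. So $m(Y_\Delta)\geq3$. By Thm.~\ref{thm:main}, the section of $\pi_1(Y_\Delta)$ induced by $s$ comes from a unique point of $Y_\Delta(K^{\rm perf})$. These points are compatible as $\Delta$ shrinks, and they define a point of $\tilde U$ fixed by $s(G_K)$.
\end{proof}

\end{document}
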